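\documentclass{amsart}

\usepackage{amssymb,amsfonts}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\FL}{\mathrm{FL}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bF}{\mathbf{F}}

\title[Short homotopies and short geodesics]{Short homotopies and short geodesics under a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the lengths of null-homotopies in $n$-manifolds with $\Ric\ge -(n-1)$ and in their Gromov-Hausdorff limits, with no assumption on volume. Our first result is that, for $r\le r_0(n)$, a loop of length at most $r$ that is contractible in the $r$-ball is contractible through loops of length at most $C(n)r$. Thus the semi-local simple connectedness of Ricci limit spaces holds with control of length. Our second result is that a closed $n$-manifold $M$ with $\Ric\ge-(n-1)$ and $\diam M\le D$ has a closed geodesic of length at most $C(n,D)\diam M$. In particular, the diameter version of Gromov's question on short closed geodesics has a positive answer when $\Ric\ge 0$.
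\end{abstract}

\maketitle

\section{Introduction}

This paper is about null-homotopies under a lower Ricci curvature bound. Let $X$ be a Ricci limit space, that is, a pointed Gromov-Hausdorff limit of complete Riemannian $n$-manifolds with $\Ric\ge-(n-1)$, where $n\ge2$. The manifolds themselves are included. For $x\in X$, the local $1$-contractibility radius $\rho(t,x)$ is the infimum of all $\rho\ge t$ such that every loop in $B_t(x)$ is contractible in $B_\rho(x)$. After Sormani and Wei had constructed the universal cover of $X$ \cite{SW01,SW04}, the property $\lim_{t\to0}\rho(t,x)=0$ was established by Pan and Wei for non-collapsing limits \cite{PanWei}, by Pan and Wang for limits with Ricci bounded covering geometry \cite{PanWang}, and by Wang in general \cite{Wang}.

These theorems say where a loop can be contracted. They do not control the lengths of the loops in the homotopy, which is what matters for the Morse theory of geodesics. Following Gromov \cite{Gr93}, we define the \emph{filling length} $\FL(\gamma)$ of a loop $\gamma$ based at $x$ as the infimum of all $L$ such that $\gamma$ can be contracted through loops of length at most $L$ based at $x$. We write $|\gamma|$ for the length of $\gamma$. Without a curvature bound, $\FL(\gamma)$ is not controlled by $|\gamma|$ and the diameter, even on a disc \cite{FK}.

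Our first result is that, under a lower Ricci bound, control of location implies control of length.

\begin{thm}\label{thm:local}
There are $r_0(n)>0$ and $C(n)$ such that the following holds. Let $X$ be a complete $n$-manifold with $\Ric\ge-(n-1)$, or a pointed Gromov-Hausdorff limit of such manifolds. Let $0<r\le r_0$, and let $\gamma$ be a loop based at $x\in X$ such that $|\gamma|\le r$ and $\gamma$ is contractible in $B_r(x)$. Then
$$\FL(\gamma)\le C(n)\,r.$$
\end{thm}

No volume bound is assumed, on the manifolds or on their local covers. If $\Ric\ge0$, then by scaling the conclusion holds for all $r>0$. Together with Wang's theorem, Theorem \ref{thm:local} gives the following.

\begin{cor}\label{cor:limit}
Let $x$ be a point of a Ricci limit space. For every $\epsilon>0$ there is $\delta>0$ such that every loop at $x$ of length at most $\delta$ can be contracted through loops at $x$ of length at most $\epsilon$.
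\end{cor}

There is a global version, which also applies to families of paths. We denote by $\Omega_{p,q}M$ the space of paths from $p$ to $q$.

\begin{thm}\label{thm:global}
Given $n$ and $D$, there is $C=C(n,D)$ such that the following holds for every closed simply connected $n$-manifold $M$ with $\Ric\ge-(n-1)$ and $\diam M\le D$:\\
(1) every loop $\gamma$ satisfies $\FL(\gamma)\le|\gamma|+C\diam M$;\\
(2) every map from a finite $m$-dimensional simplicial complex to $\Omega_{p,q}M$ is homotopic to a family of paths of length at most $C(m+1)\diam M$.
\end{thm}

The next result concerns the length $\ell(M)$ of a shortest non-constant closed geodesic in a closed $n$-manifold. Gromov asked whether $\ell(M)\le C(n)\,\mathrm{vol}(M)^{1/n}$ \cite{Gr83}, and the companion question is whether $\ell(M)\le C(n)\diam M$. The diameter bound is elementary if $\pi_1(M)\neq1$, and Croke proved both bounds for $S^2$ \cite{Croke}. In higher dimensions, Rotman \cite{Rot00} and Nabutovsky and Rotman \cite{NR03} estimated $\ell(M)$ using sectional curvature and volume bounds. Wu and Zhu bounded $\ell(M)$ for $4$-manifolds with a two-sided Ricci bound, a lower volume bound and an upper diameter bound \cite{WZ}. Rotman proved that $\ell(M)\le 8\pi n$ if $\Ric\ge n-1$ \cite{Rot24}. We need only a lower Ricci bound, of either sign.

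\begin{thm}\label{thm:geodesic}
Let $M$ be a closed $n$-manifold with $\Ric\ge-(n-1)$ and $\diam M\le D$. Then
$$\ell(M)\le C(n,D)\diam M.$$
If $M$ is simply connected, then for all $p,q\in M$ and $k\ge1$ there are $k$ distinct geodesics from $p$ to $q$ of length at most $C(n,D)\,k\diam M$.
\end{thm}

The curvature-free bound of \cite{NR13} for the length of the $k$-th geodesic is quadratic in $k$. By scaling, Theorem \ref{thm:geodesic} implies the following.

\begin{cor}
Every closed $n$-manifold with $\Ric\ge0$ has a closed geodesic of length at most $C(n)\diam M$.
\end{cor}

Our constants come from a compactness argument and are not explicit. We do not address the volume version of Gromov's question.

The idea is to contract a loop at scale $r$ by finitely many moves at scale $r/2$, through loops of length at most $Cr$. The number of moves is irrelevant, so the costs of successive scales form a geometric series. The difficulty is collapse. For example, in a circle bundle over $S^2\times S^2$ with short fibers and coprime Euler numbers $a,b$, a bounded number of moves kills the $a$-th and $b$-th powers of the fiber. The fiber itself is killed by the Euclidean algorithm, which takes arbitrarily many steps but involves only loops of bounded length. We show that the general case behaves in the same way. Modulo moves, the very short loops at a generic point generate a normal subgroup. As in \cite{FY,PanWang}, we replace a pseudo-group of short loops by a group. Here that group is virtually nilpotent by the Margulis lemma of Kapovitch and Wilking \cite{KW}, and the rearrangement lemma of Steinitz replaces the Euclidean algorithm. A Frattini subgroup argument controls the monodromy. Filling length in a fixed nilpotent group was estimated in \cite{GHR}; we need bounds that are uniform over collapsing sequences of groups.

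The paper is arranged as follows. Section 2 collects the results that we quote and states the one-scale estimate, Proposition \ref{prop:key}. In Section 3 we use local covers to construct the normal subgroup of short loops. Section 4 treats the nilpotent case. Section 5 treats extensions and completes the proof of Proposition \ref{prop:key}. The theorems above are proved in Section 6.

\tableofcontents

\section{Preliminaries}

\subsection{Lower Ricci bounds}

We use the generalized Margulis lemma in the following form, obtained from \cite[Theorem 1]{KW} by scaling and passing to a normal subgroup.

\begin{thm}\cite{KW}\label{thm:KW}
There are $\epsilon_0(n)\in(0,1/10)$ and $q(n)$ with the following property. Let $M^n$ be complete with $\Ric\ge-(n-1)$, and let $0<s\le1$. Then the image of $\pi_1(B_{\epsilon_0s}(p),p)$ in $\pi_1(B_s(p),p)$ has a normal subgroup of index at most $q$ that admits a central series of length at most $n$ with cyclic quotients.
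\end{thm}

Such a group is nilpotent of step at most $n$, and each of its subgroups is generated by $n$ elements.

A complete weighted $n$-manifold $(M,g,e^{-h}\mathrm{vol})$ with $\Ric+\nabla^2h-dh\otimes dh\ge Kg$ is an $\mathrm{RCD}(K,n+1)$ space. The pointed spaces in this class form a compact family, after normalizing the measures \cite{GMS}. We need two facts about them.

\begin{thm}\label{thm:RCD}
Let $Y$ be an $\mathrm{RCD}(K,N)$ space with $N<\infty$. Then\\
(1) $\mathrm{Isom}(Y)$ is a Lie group \cite{GSR,Sosa};\\
(2) geodesics in $Y$ do not branch \cite{Deng}.
\end{thm}

The next lemma lets us avoid incomplete local covers. It is a special case of the time change studied in \cite{HS}.

\begin{lem}\label{lem:complete}
Let $(M^n,g)$ be complete with $\Ric\ge-(n-1)$, and let $z\in M$. There is a connected open set $U$ with $B_{1/4}(z)\subset U\subset B_{1/2}(z)$, and a complete metric $\tilde g\ge g$ on $U$, such that $\tilde g=g$ on $B_{1/4}(z)$ and the universal cover of $(U,\tilde g)$ is an $\mathrm{RCD}(-C(n),n+1)$ space for a suitable weight.
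\end{lem}

\begin{proof}
By \cite[Theorem 6.33]{CC}, there is a smooth function $\phi:M\to[0,1]$ supported in $B_{1/2}(z)$, with $\phi=1$ on $B_{1/4}(z)$ and $|\nabla\phi|+|\Delta\phi|\le C(n)$. Let $U$ be the component of $\{\phi>0\}$ containing $z$. Put $u=-\log\phi$, $\tilde g=e^{2u}g$ and $h=(n-2)u$. The function $u$ is proper on $U$ and Lipschitz for $\tilde g$, so $\tilde g$ is complete. The formulas for a conformal change give
$$\Ric_{\tilde g}+\nabla^2_{\tilde g}h-dh\otimes dh=\Ric_g-(\Delta_gu)g-(n-1)(n-2)\,du\otimes du\ge-C(n)\phi^{-2}g.$$
This inequality lifts to the universal cover.
\end{proof}

The following theorem is needed only when $X$ is not a manifold.

\begin{thm}\cite{Wang}\label{thm:Wang}
In a Ricci limit space, $\lim_{t\to0}\rho(t,x)=0$ at every point $x$.
\end{thm}

\subsection{Nilpotent groups}

A finite symmetric subset $S\ni1$ of a group is a \emph{$K$-approximate group} if $S^2$ is covered by $K$ left translates of $S$. Given elements $x_1,\dots,x_k$ of a nilpotent group and positive integers $L_1,\dots,L_k$, the corresponding \emph{nilprogression} of rank $k$ consists of all products of the $x_j^{\pm1}$ in which $x_j$ and $x_j^{-1}$ together occur at most $L_j$ times.

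\begin{thm}\cite[Theorem 1.5]{Tointon}\label{thm:Tointon}
Let $S$ be a $K$-approximate group generating a nilpotent group $N$ of step at most $c$. Then there are a normal subgroup $H$ of $N$ and a nilprogression $P$ of rank at most $C(K,c)$ such that $S\subset HP\subset S^{C(K,c)}$.
\end{thm}

\begin{thm}[Steinitz; see \cite{GS}]\label{thm:Steinitz}
If finitely many vectors in the unit ball of a $k$-dimensional normed space have sum zero, then they can be ordered so that all partial sums have norm at most $k$.
\end{thm}

We write $F(A)$ for the free group on a set $A$. An \emph{identity} among words $w_1,\dots,w_m\in F(A)$ is a formal product $\prod_jg_jw_{l_j}^{\pm1}g_j^{-1}$, with $g_j\in F(A)$, that equals $1$ in $F(A)$.

\begin{lem}\label{lem:identities}
Let $\langle A\mid w_1,\dots,w_m\rangle$ be a finite presentation of a virtually nilpotent group $Q$. There is a finite set of identities with the following property. Suppose that $F(A)$ acts on a group $N$, and that elements $r_l\in Nw_l\subset N\rtimes F(A)$ centralize $N$. If these identities hold with $r_l$ in place of $w_l$, then the normal closure $Z$ of $\{r_1,\dots,r_m\}$ satisfies $Z\cap N=1$.
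\end{lem}

\begin{proof}
The group $Z$ centralizes $N$ and is generated by the $F(A)$-conjugates of the $r_l$. Conjugation by $r_l$ and by $w_l$ agree on $Z$. Hence $w_l\mapsto r_l$ defines an equivariant surjection $e:\mathcal C\to Z$, where $\partial:\mathcal C\to F(A)$ is the free crossed module on the $w_l$. Moreover, $Z\cap N=e(\ker\partial)$. By Whitehead \cite{Whitehead}, $\ker\partial$ is $\pi_2$ of the presentation complex, which is a submodule of $\mathbb Z[Q]^m$. The ring $\mathbb Z[Q]$ is Noetherian \cite{Hall}. Take identities that represent a finite set of generators of this module.
\end{proof}

\subsection{Moves}\label{sec:moves}

Paths are rectifiable, and juxtaposition denotes concatenation. Unless parametrizations are mentioned, we identify paths that differ by a monotone reparametrization.

\begin{defn}
An \emph{$r$-relator} is a loop of length at most $r$ that is contractible in the $r$-ball about its base point. An \emph{$r$-move} replaces a subpath $\alpha$ of a path by a path $\beta$ with the same endpoints, where $\alpha\beta^{-1}$ is an $r$-relator. If $\cD$ is a set of loops, a \emph{$\cD$-move} inserts or deletes a subloop belonging to $\cD$.
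\end{defn}

A backtrack $\alpha\alpha^{-1}$ of any length can be removed by $r$-moves without increasing length. Sections 3 to 5 prove the following proposition. The set $\cD$ is needed only for limit spaces, and may be taken empty on a first reading.

\begin{prop}\label{prop:key}
Given $n$ and $1\le R\le R'$, there is $C=C(n,R,R')$ with the following property. Let $M^n$ be complete with $\Ric\ge-(n-1)$, and suppose that the image of $\pi_1(B_R(p),p)$ in $\pi_1(B_{R'}(p),p)$ is virtually nilpotent. Let $\cD$ be a set of loops in $B_R(p)$ of length at most $1$. Let $\gamma$ be a loop at $p$ with $|\gamma|\le R$ that is contractible in $B_R(p)$ after discs are attached along the loops in $\cD$. Then $\gamma$ can be reduced to the constant loop by $1$-moves and $\cD$-moves, through loops of length at most $C$.
\end{prop}

The next lemma explains how an estimate at one scale produces a homotopy.

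\begin{lem}\label{lem:iterate}
Let $X$ be a complete metric space. Suppose that, for every $r\le r_0$, every $r$-relator can be reduced to the constant loop by $(r/2)$-moves through loops of length at most $Cr$. Then every $r$-relator with $r\le r_0$ has filling length at most $2(C+1)r$.
\end{lem}

\begin{proof}
An $(r/2)$-move from $\alpha$ to $\beta$ can be carried out by growing the backtrack $\beta^{-1}\beta$ continuously after $\alpha$, and then deleting $\alpha\beta^{-1}$. So an $r$-relator $\gamma$ is joined to the constant loop by a family $\gamma_s$, $s\in[0,1]$, of parametrized loops of length at most $(C+1)r$. This family is continuous in the uniform metric except for finitely many jumps. At each jump, a subloop that is an $(r/2)$-relator is replaced by the constant loop on the same parameter interval. We arrange that $\gamma_s$ is independent of $s$ on an interval before each jump.

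On each such interval, insert the same construction for the subloop in question, and repeat. After $j$ stages the jumps have size at most $2^{-j}r$. The next stage changes $\gamma_s$ by at most $(C+2)2^{-j}r$ in the uniform metric, and increases its length by at most $(C+1)2^{-j}r$. Hence the families converge uniformly to a continuous null-homotopy. The length bound follows from lower semicontinuity of length.
\end{proof}

\section{The subgroup of short loops}

Suppose that Proposition \ref{prop:key} fails for some $n,R,R'$. Then there are $(M_i,p_i,\cD_i,\gamma_i)$ satisfying its hypotheses such that $\gamma_i$ cannot be reduced through loops of length at most $i$. We keep this sequence until the end of Section 5. Fix a non-principal ultrafilter on $\mathbb N$. Limits, and the phrase ``almost all $i$'', refer to this ultrafilter. Let $X$ be the limit of $(M_i,p_i)$.

A \emph{point} is a sequence $x=(x_i)$, $x_i\in M_i$, with $d(x_i,p_i)$ bounded. It has a limit in $X$. A \emph{path} between two points is a sequence of paths of bounded length. Two paths $\alpha,\beta$ with the same endpoints are \emph{equivalent} if there is $E<\infty$ such that, for almost all $i$, a finite chain of $1$-moves and $\cD_i$-moves joins $\alpha_i$ to $\beta_i$ through paths of length at most $E$. The number of moves may depend on $i$ in any way. The equivalence classes form a groupoid $\Pi$. We put
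$$\cG=\Pi(p,p).$$
By our choice of the sequence, $\gamma=(\gamma_i)$ is non-trivial in $\cG$. We shall show that it is trivial.

\begin{rem}[Uniformity]\label{rem:uniform}
Let $W_i$ be sets, and let $\mathcal P_E(w)$, $w\in W_i$, be a property that becomes weaker as $E\in\mathbb N$ increases. Suppose that for every sequence $w_i\in W_i$ there is $E$ such that $\mathcal P_E(w_i)$ holds for almost all $i$. Then there is a single $E$ such that, for almost all $i$, $\mathcal P_E$ holds on all of $W_i$. To see this, apply the hypothesis to elements $w_i$ that violate $\mathcal P_E$ for the largest possible $E\le i$.
\end{rem}

The geometric part of the proof is the following proposition.

\begin{prop}\label{prop:normal}
There are a normal subgroup $\cN$ of $\cG$, a point $x$, and a path $\sigma$ from $p$ to $x$ such that:\\
(1) for all small $\epsilon>0$, $\cN$ is generated by the classes $\sigma\lambda\sigma^{-1}$, where $\lambda$ runs over the loops at $x$ with $|\lambda_i|\le\epsilon$;\\
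(2) for each $L$, the loops at $p$ of length at most $L$ lie in finitely many cosets of $\cN$.
\end{prop}

We first work near a fixed point $z=(z_i)$. Let $(U_i,\tilde g_i)$ be given by Lemma \ref{lem:complete}, and let $Y$ be the limit of their universal covers, based at lifts of $z_i$. It is an $\mathrm{RCD}(-C,n+1)$ space. Define a groupoid $\Pi_z$ in the same way as $\Pi$, using paths in $U_i$, lengths measured by $\tilde g_i$, and moves given by loops of length at most $1$ that are contractible in $U_i$. These loops are $1$-relators in $M_i$, so there is a natural morphism $\Pi_z\to\Pi$.

On the set of morphisms of $\Pi_z$ starting at $z$, let $d(\alpha,\beta)$ be the infimum of the limit lengths of the paths representing $\alpha^{-1}\beta$. Let $\hat Y$ be the associated metric space. It is a length space, and is a version of the $\delta$-covers of \cite{SW01}. Lifting paths defines a surjective $1$-Lipschitz map $\hat Y\to Y$. This map takes each ball of radius $1/8$ isometrically onto a ball of radius $1/8$, because every triangle of perimeter at most $1$ in the universal cover of $U_i$ gives a move. Thus $\hat Y$ is proper and geodesic, and its geodesics do not branch.

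The group $\Gamma=\Pi_z(z,z)$ acts isometrically on $\hat Y$ by concatenation. Let $G$ be the closure of its image in $\mathrm{Isom}(\hat Y)$. Elements of $G$ descend to $Y$, and the homomorphism $G\to\mathrm{Isom}(Y)$ has discrete kernel. Hence $G$ is a Lie group by Theorem \ref{thm:RCD}. Let $G_0$ be its identity component, and put
$$H_y=\{g\in G\mid gy\in G_0y\},\qquad G_1=\bigcap_{y\in\hat Y}H_y.$$
These subgroups are open, and $G_1$ is normal. Part (1) of the next lemma is the gap lemma of \cite[Section 6]{PanWang}; compare \cite{KW}.

\begin{lem}\label{lem:generic}
(1) Let $y\in\hat Y$. For all small $\epsilon>0$, the elements $g\in\Gamma$ with $d(gy,y)<\epsilon$ generate the preimage of $H_y$ in $\Gamma$.\\
(2) The set of $y$ with $H_y=G_1$ is open, dense and $G$-invariant.
\end{lem}

\begin{proof}
(1) The compact set $\{g\in G\mid d(gy,y)\le1\}\setminus H_y$ contains no element fixing $y$. So for small $\epsilon$, the open symmetric set $O=\{g\in G\mid d(gy,y)<\epsilon\}$ lies in $H_y$. It generates $H_y$, because it contains the isotropy group at $y$ and a neighborhood of the identity. Suppose that $g\in\Gamma$ maps to $h_1\cdots h_m$ with $h_j\in O$. We approximate $h_1,\dots,h_{m-1}$ by elements of $\Gamma$ and solve for the last factor. This writes $g$ as a product of elements of $\Gamma$ that map into $O$.

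(2) For $g\in G$, the set $F_g=\{y\mid gy\in G_0y\}$ is closed and $G_0$-invariant. It depends only on the coset $gG_0$, and only finitely many cosets have $F_g$ meeting a given ball. So it suffices to show that $F_g=\hat Y$ whenever $F_g$ contains a ball $B$. Note that for $y'\in B$ and $w\in\hat Y$,
\begin{equation}\label{eq:orbit}
d(y',G_0gw)=d(G_0gy',G_0gw)=d(y',G_0w).
\end{equation}
Let $y$ be the center of $B$. In any orbit other than $G_0y$, choose a point $w$ closest to $y$. Let $y'\in B$ be an interior point of a geodesic from $y$ to $w$. Then $d(y',G_0w)=d(y',w)$. By \eqref{eq:orbit} there is $w'\in G_0gw$ with $d(y',w')=d(y',w)$. By \eqref{eq:orbit} at $y$,
$$d(y,w')\ge d(y,w)=d(y,y')+d(y',w').$$
We have found two geodesics of equal length, ending at $w$ and at $w'$, with the same initial segment from $y$ to $y'$. Since geodesics do not branch, $w'=w$. Thus $w\in F_g$.
\end{proof}

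Taking endpoints defines a map $\hat Y\to X$. Over $B_{1/4}(z)$, this map is continuous, open and surjective, and its fibers are the $G$-orbits. So the set in Lemma \ref{lem:generic}(2) projects to an open dense subset of $B_{1/4}(z)$. We call the points with limit in this subset \emph{generic for $z$}.

\begin{proof}[Proof of Proposition \ref{prop:normal}]
Fix a family of points $z$ whose limits form a locally finite $(1/100)$-net of $X$. Call a point $x$ \emph{good} if it is generic for every $z$ in this family with $\lim d(x_i,z_i)<1/4$. The limits of good points are dense in $X$.

Let $x$ be good. By Lemma \ref{lem:generic}(1), the subgroup of $\Pi(x,x)$ generated by loops of limit length less than $\epsilon$ is independent of $\epsilon$ when $\epsilon$ is small. Denote it by $\cN_x$. If $x\in B_{1/4}(z)$ and $\alpha$ is any morphism of $\Pi_z$ from $z$ to $x$, then $\cN_x$ is the image of $\alpha^{-1}\Gamma_1\alpha$, where $\Gamma_1\subset\Gamma$ is the preimage of $G_1$.

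This has two consequences for paths $\beta$ of length at most $1/10$ between good points $x$ and $x'$. Note that all these paths lie in one ball $B_{1/4}(z)$. First,
\begin{equation}\label{eq:transport}
\beta\,\cN_{x'}\,\beta^{-1}=\cN_x.
\end{equation}
Second, for fixed $x$ and $x'$, these paths lie in finitely many cosets $\cN_x\beta$. This is because a compact subset of $G$ meets only finitely many cosets of the open subgroup $G_1$.

Fix a family of good points whose limits form a locally finite $(1/100)$-net. Choose $x$ in this family and a path $\sigma$ from $p$ to $x$. By inserting backtracks, we see that every loop at $x$ of length at most $L$ is equivalent to a concatenation of at most $100L+1$ paths of length at most $1/10$. The endpoints of these paths belong to a finite subset of the family, depending only on $L$. By \eqref{eq:transport}, $\cN_x$ is normal in $\Pi(x,x)$. By \eqref{eq:transport} and the second consequence, these loops lie in finitely many cosets of $\cN_x$. So $\cN=\sigma\cN_x\sigma^{-1}$ has the required properties.
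\end{proof}

\section{Groupfication in the nilpotent case}

A \emph{family of loops} is a sequence $S=(S_i)$ of sets of loops at $p_i$, with a common bound on their lengths. We allow $S_i$ to be an indexed set. Let $\langle S\rangle\subset\cG$ be the subgroup generated by all sequences $s_i\in S_i$. A \emph{bounded word} in $S$ is a sequence $w_i\in F(S_i)$ of bounded word length. It represents an element of $\langle S\rangle$, and we call it \emph{null} if this element is trivial. A \emph{null family} is a sequence $\cR=(\cR_i)$ of subsets $\cR_i\subset F(S_i)$, with a common bound on word length, such that every sequence $r_i\in\cR_i$ is null. By Remark \ref{rem:uniform}, the loops in a null family can be reduced with a common length bound, for almost all $i$.

\begin{defn}
A family of loops $S$ is \emph{tame} if the following holds for every null family $\cR$: any bounded word $w$, with $w_i$ in the normal closure of $\cR_i$ in $F(S_i)$ for almost all $i$, is null.

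It is \emph{admissible} if it is tame and, for some null family $\cR$ and almost all $i$, the groups $\langle S_i\mid\cR_i\rangle$ can be generated by a bounded number of elements and have normal nilpotent subgroups of bounded index and step.
\end{defn}

In the definition of tameness, $w_i$ may be a product of arbitrarily many conjugates of relators, by arbitrarily long words.

\begin{lem}\label{lem:sub}
If $S$ is tame and $\langle S'\rangle\subset\langle S\rangle$, then $S'$ is tame.
\end{lem}

\begin{proof}
By Remark \ref{rem:uniform}, the loops in $S_i'$ are equivalent to words in $S_i$, with common bounds on the word lengths and on the lengths in the chains of moves. Substitution gives homomorphisms $F(S_i')\to F(S_i)$ that take bounded words to bounded words with the same class in $\cG$. They also preserve membership in normal closures.
\end{proof}

The goal of this section is the following.

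\begin{prop}\label{prop:nilpotent}
Given $K$ and $n$, there is $m=m(K,n)$ with the following property. Let $S$ be a family of loops in which $S_i$ is indexed by a $K$-approximate group generating a group $N_i$. Suppose that $N_i$ is nilpotent of step at most $n$, and that all its subgroups are generated by $n$ elements. Suppose also that the words of length at most $m$ that are trivial in $N_i$ form a null family. Then $\langle S\rangle=\langle B\rangle$ for an admissible family $B$.
\end{prop}

We need two lemmas on a simply connected nilpotent Lie group $\bF$ with a left-invariant Riemannian metric. We write $\bF_\rho$ for the closed $\rho$-ball about the identity. The first lemma is a nilpotent version of Theorem \ref{thm:Steinitz}.

\begin{lem}\label{lem:rearrange}
Given $\bF$, $c$ and $\rho$, there is $C$ with the following property. Let $J$ be a nilpotent group of step at most $c$, generated by a symmetric set $T$. Let $\pi:J\to\bF$ be a homomorphism with $\pi(T)\subset\bF_\rho$. Then:\\
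(1) the smallest connected subgroup $V\supset\pi(J)$ of the form $\exp\mathfrak v$ satisfies $V\subset\pi(J)\bF_C$;\\
(2) every $g\in J$ with $\pi(g)\in\bF_\rho$ is a product $t_1\cdots t_N$, with $t_j\in T$ and $\pi(t_1\cdots t_j)\in\bF_C$ for all $j$.
\end{lem}

\begin{proof}
We use induction on $c$, the case of the trivial group being clear. The constant $C$ may increase from line to line. The group $J'=[J,J]$ has smaller step. It is generated by the iterated commutators of elements of $T$ of weights $2,\dots,c$, which are words of bounded length. So the lemma applies to $J'$. Let $V'$ be the corresponding connected subgroup. Then $V'$ is normal in $V$, and $V/V'$ is a vector space spanned by the image of $T$.

(1) Choose $t_1,\dots,t_k\in T$ that map to a basis of $V/V'$. Modulo $V'$, each element of $V$ is a product of real powers of the $\pi(t_j)$. Separating integer and fractional parts gives $V\subset\pi(J)V'\bF_C$. Now apply (1) to $J'$.

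(2) Let $\Sigma\subset V/V'$ be the closed convex hull of the image of $T\cup\{g^{\pm1}\}$. It is the unit ball of a norm. By Carath\'eodory's theorem, every point of $\Sigma$ has a preimage in $V\cap\bF_C$. Write $g$ as a word in $T$, and apply Theorem \ref{thm:Steinitz} to its letters together with $g^{-1}$. We obtain an ordering $t_1,\dots,t_N$ of the letters such that each $g_j=t_1\cdots t_j$ maps into $(k+1)\Sigma$. Thus
$$\pi(g_j)\in V'\bF_C\subset\pi(J')\bF_{C},$$
and $g_N\in J'g$. Choose $e_j\in J'g_j$ with $\pi(e_j)\in\bF_C$, $e_0=1$ and $e_N=g$. Then $e_j=e_{j-1}t_jf_j$, where $f_j\in J'$ and $\pi(f_j)\in\bF_C$. Apply (2) for $J'$ to each $f_j$ and concatenate the words.
\end{proof}

The second lemma is a standard property of nilprogressions; compare \cite{Tointon}. Let $\bF$ be the free nilpotent Lie group of rank $k$ and step $n$, with Lie algebra generators $X_1,\dots,X_k$ of unit length. For positive integers $L_j$, the elements $y_j=\exp(X_j/L_j)$ generate a lattice $\Lambda$, which is the free nilpotent group on them. It contains the fixed cocompact lattice $\Lambda_1$ generated by the $\exp X_j$. Let $\tilde P\subset\Lambda$ be the nilprogression defined by the $y_j$ and $L_j$. Clearly $\tilde P\subset\bF_k$.

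\begin{lem}\label{lem:box}
$\Lambda\cap\bF_\rho\subset\tilde P^{\,C}$, where $C$ depends only on $\bF$ and $\rho$.
\end{lem}

\begin{proof}
We use descending induction along the lower central series $\Lambda^{(j)}$. Let $\lambda\in\Lambda^{(j)}\cap\bF_\rho$. Modulo $\Lambda^{(j+1)}$, it is a product of powers $u^a$ of the basic commutators $u$ of weight $j$. Suppose that $u$ has entries $y_{l_1},\dots,y_{l_j}$. The component of $\log u$ in degree $j$ is then a fixed basis vector divided by $L_{l_1}\cdots L_{l_j}$. Hence $|a|\le CL_{l_1}\cdots L_{l_j}$. Division with remainder writes $a$ as a sum of boundedly many products $a_1\cdots a_j$ with $|a_s|\le L_{l_s}$. Modulo $\Lambda^{(j+1)}$, the power $u^{a_1\cdots a_j}$ equals the same commutator with entries $y_{l_s}^{a_s}$, and this lies in $\tilde P^{\,C}$. Thus $\lambda\in\tilde P^{\,C}\cdot(\Lambda^{(j+1)}\cap\bF_C)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nilpotent}]
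Apply Theorem \ref{thm:Tointon} to obtain $S_i\subset H_iP_i\subset S_i^C$. Let $k\le C(K,n)$ be the rank of $P_i$ for almost all $i$, and let $\Lambda^i\subset\bF$ be the lattice with the side lengths of $P_i$. Let $e_i:\Lambda^i\to N_i$ send the $y_j$ to the generators of $P_i$. We define
$$\hat N_i=\{(\nu,\lambda)\in N_i\times\Lambda^i\mid \nu\in H_i\,e_i(\lambda)\}\cong H_i\rtimes\Lambda^i.$$
This group is nilpotent of step at most $n$, and it is generated by $n+k$ elements. We regard $\Lambda_1\subset\Lambda^i$ as subgroups of $\hat N_i$. For $g=(\nu,\lambda)$, put $\|g\|=d(1,\lambda)$.

Choose $\rho\ge k$, depending only on $\bF$, such that $\Lambda_1$ is $(\rho/3)$-dense in $\bF$ and is presented by the generators $\Lambda_1\cap\bF_{3\rho}$ with the relations of length at most $3$. Let
$$B_i=\{g\in\hat N_i\mid\|g\|\le\rho\},\qquad B_i^+=\{g\in\hat N_i\mid\|g\|\le3\rho\}.$$
Every $g\in\hat N_i$ is a word in $B_i$ whose length is bounded in terms of $\|g\|$. By Lemma \ref{lem:box}, the image in $N_i$ of each $g\in B_i^+$ is a word in $S_i$ of length at most $C_1(K,n)$. We choose such a word and attach its loop to $g$. This makes $B$ and $B^+$ families of loops. Put $m=3C_1$. Then the relations of length at most $3$ among the elements of $B_i^+$ form a null family. Also $\langle B\rangle=\langle S\rangle$, because the image of $B_i$ contains $S_i$.

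We claim that every bounded word in $B$ that is trivial in $\hat N_i$ is null. Approximate each of its partial products within $\rho/3$ by an element of $\Lambda_1$. Using relations of length at most $3$ in $B_i^+$, we turn the word into a word of the same length in the fixed finite set $\Lambda_1\cap\bF_{3\rho}$. There are finitely many such words, and those that are trivial can be reduced by the defining relations of $\Lambda_1$. This proves the claim. The same argument, applied to words of any length, shows that $\hat N_i$ is presented by $B_i$ and relations of bounded length. It remains to prove that $B$ is tame.

Let $\cR$ be a null family, and let $w$ be a bounded word in its normal closure. Let $T_i$ consist of the words $[r,b_1,\dots,b_j]^{\pm1}$, where $r\in\cR_i^{\pm1}$, $b_s\in B_i$ and $0\le j<n$. These words form a null family. Their images generate the normal closure $J_i$ of $\cR_i$ in $\hat N_i$. By Lemma \ref{lem:rearrange}, we have $w_i=t_1\cdots t_N$ in $\hat N_i$, where $t_j\in T_i$ and the norms of all partial products are bounded independently of $i$.

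Represent the partial products by words $v_j$ in $B_i$ of bounded length, with $v_0$ empty and $v_N=w_i$. Each $v_{j-1}t_jv_j^{-1}$ has bounded length and is trivial in $\hat N_i$. By the claim and Remark \ref{rem:uniform}, the loops $v_{j-1}$ and $v_j$ are joined by a chain of moves with a length bound independent of $i$ and $j$. Performing these chains one after another shows that $w$ is null.
\end{proof}

\section{Extensions and the proof of Proposition \ref{prop:key}}

Conjugating a short loop by a long one may produce a new short loop, and each further conjugation costs length. The next lemma will show that a bounded number of conjugations is enough.

\begin{lem}\label{lem:Frattini}
Let $W$ be a finitely generated virtually nilpotent group. There is $T=T(W)$ with the following property. Let $\Psi$ be a set of endomorphisms of $W$, and let $K_1$ be a normal subgroup. Let $K_{t+1}$ be the normal closure of $K_t\cup\bigcup_{\psi\in\Psi}\psi(K_t)$. Then $K_{T+1}=K_T$.
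\end{lem}

\begin{proof}
Choose a fully invariant nilpotent subgroup $V\subset W$ of finite index. For instance, take the intersection of the kernels of all homomorphisms to groups of order at most $q$, with $q$ large. There is $b$ such that every subgroup of $V$ is generated by $b$ elements. Put $K=\bigcup K_t$ and $L=K\cap V$. For a prime $\ell$, put $L_\ell=L^\ell[L,L]$. These subgroups are normal in $W$ and $\Psi$-invariant.

The subgroups $K_tL_\ell$ obey the same recursion as the $K_t$. So they increase strictly until they reach $K$. A chain of subgroups of $K/L_\ell$ has at most $b+\log_2[W:V]$ strict inclusions. Hence $K=K_TL_\ell$ for some $T=T(W)$ and all $\ell$. It follows that $L=(K_T\cap L)L_\ell$ for all $\ell$. So $K_T\cap L$ surjects onto the finitely generated abelian group $L/[L,L]$. Since $L$ is nilpotent, $L\subset K_T$. Therefore $K=K_T$.
\end{proof}

We regard a finite subset $A\subset\cG$ as a family of loops by choosing representatives.

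\begin{prop}\label{prop:extension}
Let $S$ be admissible, and let $A\subset\cG$ be a finite set normalizing $\langle S\rangle$. If $Q=\langle S\cup A\rangle/\langle S\rangle$ is virtually nilpotent, then $S\cup A$ is tame. If $Q$ is finite, then $S\cup A$ is admissible.
\end{prop}

\begin{proof}
We omit the index $i$, and all statements are for almost all $i$. For $a\in A^{\pm1}$ and $s\in S$, Remark \ref{rem:uniform} gives words $\phi_a(s)$ in $S$ such that the words
\begin{equation}\label{eq:conj}
asa^{-1}\phi_a(s)^{-1}
\end{equation}
form a null family. Extend $\phi_a$ to an endomorphism of $F(S)$. It takes null families to null families.

For a word $u$ in $S\cup A$, let $\bar u\in F(A)$ be obtained by deleting the letters in $S$. If $\bar u=1$, we can use \eqref{eq:conj} to rewrite $u$ as a word $u^\flat$ in $S$. The length of $u^\flat$ is bounded in terms of that of $u$, and a bounded word $u$ has the same class in $\cG$ as $u^\flat$.

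Fix a finite presentation $Q=\langle A\mid w_1,\dots,w_m\rangle$. Choose bounded words $\nu_l$ in $S$ such that $r_l=\nu_lw_l$ is null. For each $v\in F(A)$ that is trivial in $Q$, fix an expression of $v$ as a product of conjugates of the $w_l^{\pm1}$. Let $v^\sharp$ be the same expression with $r_l$ in place of $w_l$. It is a null word, and deleting its letters in $S$ gives $v$.

Now let $\cR$ be a null family in $S\cup A$. The words $\bar r$, $r\in\cR$, lie in a fixed finite set and are trivial in $Q$. Let $\cR^0$ be the null family in $S$ that consists of:\\
(a) the relators in the definition of admissibility of $S$;\\
(b) the words $\phi_a(\phi_{a^{-1}}(s))s^{-1}$, for $a\in A^{\pm1}$ and $s\in S$;\\
(c) the words $[r_l,s]^\flat$, for $s\in S$ and $1\le l\le m$;\\
(d) the words $u^\flat$, where $u$ is one of the identities of Lemma \ref{lem:identities} with $r_l$ in place of $w_l$;\\
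(e) the words $(r(\bar r^\sharp)^{-1})^\flat$, for $r\in\cR$.\\
Define
$$\cR^{t+1}=\cR^t\cup\bigcup_{a\in A^{\pm1}}\phi_a(\cR^t),\qquad N^t=\langle S\mid\cR^t\rangle.$$
For each fixed $t$, $\cR^t$ is a null family, and $\phi_a$ induces a homomorphism $N^t\to N^{t+1}$.

We claim that $N^{T+1}=N^T$ for some $T$ independent of $i$. By (a), there are $b,q,c$ such that $N^0$ is generated by $b$ elements and has a normal nilpotent subgroup of index at most $q$ and step at most $c$. In the free group of rank $b$, let $V$ be the intersection of the kernels of all homomorphisms to groups of order at most $q$. Let $W$ be the quotient of this free group by the $(c+1)$-st term of the lower central series of $V$. Then $W$ is a fixed virtually nilpotent group, and there is a surjection $W\to N^0$. Since we divided by a fully invariant subgroup, any choice of images for the $b$ generators defines an endomorphism of $W$. So $\phi_a:N^0\to N^1$ lifts to an endomorphism $\psi_a$ of $W$. Let $K_t$ be the kernel of $W\to N^t$. For $t\ge1$, $K_{t+1}$ is the normal closure of $K_t$ and the subgroups $\psi_a(K_t)$. The claim follows from Lemma \ref{lem:Frattini}.

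Put $N=N^T$. By the claim and (b), the $\phi_a$ define an action of $F(A)$ on $N$ by automorphisms. The words \eqref{eq:conj} are trivial in $N\rtimes F(A)$. Let $Z$ be the normal closure of the $r_l$ in this group. By (c), (d) and Lemma \ref{lem:identities}, we have $Z\cap N=1$. By (e), $\cR$ maps into $Z$.

Let $w$ be a bounded word in the normal closure of $\cR$. Then $w$ maps into $Z$. The word $\bar w$ is independent of $i$ and is trivial in $Q$. The bounded word $w'=(w(\bar w^\sharp)^{-1})^\flat$ maps into $Z\cap N=1$. In other words, $w'$ lies in the normal closure of the null family $\cR^T$ in $F(S)$. Since $S$ is tame, $w'$ is null, and so is $w$. Thus $S\cup A$ is tame.

Finally, suppose that $Q$ is finite. Consider the group generated by $S\cup A$ with the relators (a), \eqref{eq:conj} and $r_1,\dots,r_m$. In it, $S$ generates a normal subgroup of index $|Q|$. Hence $S\cup A$ is admissible.
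\end{proof}

\begin{cor}\label{cor:N}
$\cN=\langle S\rangle$ for an admissible family $S$.
\end{cor}

\begin{proof}
Let $x$ and $\sigma$ be as in Proposition \ref{prop:normal}. We use $\sigma$ to regard loops at $x$ as loops at $p$. Let $\epsilon\le\epsilon_0$ be small. Let $\Sigma_i\subset\pi_1(B_1(x_i),x_i)$ be the set of classes of loops of length at most $\epsilon$, and choose one such loop for each class. A relation of length at most $1/\epsilon$ among the elements of $\Sigma_i$ is a $1$-relator. So these relations form a null family, and $\langle\Sigma\rangle=\cN$. By relative volume comparison in the universal cover of $B_1(x_i)$, the set $\Sigma_i$ is a $K(n)$-approximate group.

By Theorem \ref{thm:KW}, the group generated by $\Sigma_i$ has a normal subgroup $N_i$ of index at most $q$, which is nilpotent of step at most $n$ and whose subgroups are all generated by $n$ elements. Choose coset representatives $A_i\subset\Sigma_i^q$, with $1\in A_i$. They define a finite subset $A\subset\cG$. Put $\Sigma_i'=\Sigma_i^{2q+1}\cap N_i$. By Schreier's lemma, a word of length $j$ in $\Sigma_i$ that lies in $N_i$ equals a word of length at most $j$ in $\Sigma_i'$. The set $\Sigma_i'$ is a $K'(n)$-approximate group. Indeed, its square is covered by boundedly many translates $g\Sigma_i$, and each $g\Sigma_i\cap N_i$ lies in a translate of $\Sigma_i^2\cap N_i$.

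None of these constants depends on $\epsilon$. So we can choose $\epsilon$ small enough that Proposition \ref{prop:nilpotent} applies to $\Sigma'$. This gives an admissible family $B$ with $\langle B\rangle=\langle\Sigma'\rangle$. For $a,a'\in A_i$, $s\in\Sigma_i$ and $s'\in\Sigma_i'$, relations of length at most $C(n)$ express $a^{\pm1}s'a^{\mp1}$ as a word in $\Sigma_i'$. Similar relations express each of $s$ and $aa'$ as such a word times an element of $A_i$. For small $\epsilon$, all these relations are null. Then $A$ normalizes $\langle B\rangle$, $\langle B\cup A\rangle=\cN$, and $\cN/\langle B\rangle$ is finite. By Proposition \ref{prop:extension}, $S=B\cup A$ is admissible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
For $\rho\in\{R,R'\}$, let $T_i^\rho$ be the set of loops at $p_i$ in $B_\rho(p_i)$ of length at most $3\rho$. Let $\cR_i^\rho$ be the set of words of length at most $3$ in $T_i^\rho$ that are contractible in $B_\rho(p_i)$ and can be reduced by $1$-moves through loops of length at most $20\rho$. This is a null family.

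We claim that $\pi_1(B_\rho(p_i),p_i)=\langle T_i^\rho\mid\cR_i^\rho\rangle$. For each $v\in B_\rho(p_i)$, choose a minimal geodesic $\sigma_v$ from $p_i$ to $v$. For a path $\alpha$ in $B_\rho(p_i)$ from $u$ to $v$, put $t(\alpha)=\sigma_u\alpha\sigma_v^{-1}$. This loop belongs to $T_i^\rho$ if $|\alpha|\le1$, or if $\alpha$ is an initial segment of a loop in $T_i^\rho$. The relations $t(\alpha\beta)=t(\alpha)t(\beta)$ express each generator as a product of loops $t(\alpha)$ with $\alpha$ arbitrarily short. Bigons and triangles of short paths in small convex balls also give elements of $\cR_i^\rho$. The claim follows by subdividing null-homotopies.

Let $S$ be as in Corollary \ref{cor:N}. By Proposition \ref{prop:normal}(2), the sequences in $T^{R'}$ lie in finitely many cosets $a_1\cN,\dots,a_k\cN$. By Remark \ref{rem:uniform}, for almost all $i$ we can assign to every $t\in T_i^{R'}$ an index $j(t)$ such that $t$ is equivalent, with common bounds, to $a_{j(t)}$ times a word in $S_i$. For almost all $i$, the map $t\mapsto a_{j(t)}\cN$ kills $\cR_i^{R'}$. Otherwise a sequence of relators would be non-trivial in $\cG/\cN$. So this map defines a homomorphism
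$$\pi_1(B_{R'}(p_i),p_i)\to\cG/\cN.$$

The set $A=\{a_{j(t)}\mid t\in T_i^R\}$ is the same for almost all $i$. The subgroup of $\cG/\cN$ generated by $A$ is a quotient of the image of $\pi_1(B_R(p_i),p_i)$ in $\pi_1(B_{R'}(p_i),p_i)$. By hypothesis, it is virtually nilpotent. Thus $S\cup A$ is tame by Proposition \ref{prop:extension}. Since $\langle T^R\rangle\subset\langle S\cup A\rangle$, the family $T^R$ is tame by Lemma \ref{lem:sub}.

The loops $t(\delta)$, $\delta\in\cD_i$, belong to $T_i^R$ and form a null family. By hypothesis, the letter $\gamma_i\in T_i^R$ lies in the normal closure of these loops and $\cR_i^R$. Hence $\gamma$ is trivial in $\cG$. This contradicts the choice of the sequence in Section 3.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Put $r_0=\epsilon_0/2$. We verify the hypothesis of Lemma \ref{lem:iterate}. Let $\gamma$ be an $r$-relator at $x$ with $r\le r_0$, and rescale so that $r=10$. We must reduce $\gamma$ by $5$-moves through loops of length at most $C(n)$. By Theorem \ref{thm:KW}, Proposition \ref{prop:key} applies to the rescaled manifolds with $R=12$ and $R'=12/\epsilon_0$. Let $C\ge12$ be its constant. If $X$ is a manifold, we are done by taking $\cD=\emptyset$.

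In general, let $(M_i,x_i)\to(X,x)$. By Theorem \ref{thm:Wang} and compactness, there is $\delta\in(0,1/10)$ such that every loop in $B_{C+20}(x)$ of length at most $4\delta$ is a $1$-relator. Fix $\eta$ much smaller than $\delta/C$. For one large $i$, choose pointed $\eta$-approximations $f$ and $f'$, almost inverse to each other, from $B_{C+20}(x_i)$ to $B_{C+20}(x)$ and back.

Cut $\gamma$ into at most $20/\delta+1$ arcs of length at most $\delta/2$. Let $\gamma_i$ be the broken geodesic through the $f'$-images of the division points. Then $|\gamma_i|\le11$. Triangulate a null-homotopy of $\gamma$ finely, map the vertices by $f'$, and join them by minimal geodesics. This shows that $\gamma_i$ is contractible in $B_{12}(x_i)$ modulo the set $\cD$ of all loops of length at most $3\delta$ in that ball. By Proposition \ref{prop:key}, $\gamma_i$ can be reduced by $1$-moves and $\cD$-moves through loops of length at most $C$.

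Let $\beta$ be one of these loops. Cut it into at most $10C/\delta$ arcs of length at most $\delta$, and join the $f$-images of the division points by minimal geodesics. We call the result a \emph{shadow} of $\beta$. It has length at most $C+1$. Any two shadows of $\beta$ are related by inserting and deleting vertices one at a time, passing through the common refinement. Each step is given by a loop of length at most $4\delta$. So they are joined by $1$-moves through loops of length at most $C+2$. In the same way, $\gamma$ is joined to a shadow of $\gamma_i$.

For each move in $M_i$, choose shadows that have the endpoints of the replaced subpath as vertices and agree outside it. They differ by a shadow of a $1$-relator, or of a loop in $\cD$. The latter can be taken of length at most $4\delta$. The former has length at most $2$. Transferring a finely triangulated disc by $f$ shows that it is a product of conjugates of loops of length at most $4\delta$, inside the $2$-ball about its base point. It is therefore contractible in the $3$-ball. In both cases the shadows differ by a $5$-move. Thus $\gamma$ can be reduced by $5$-moves through loops of length at most $C+2$.
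\end{proof}

Corollary \ref{cor:limit} follows at once from Theorems \ref{thm:local} and \ref{thm:Wang}. The passage from loops to families in the next proof is a variant of the method of Nabutovsky and Rotman \cite{NR13}.

\begin{proof}[Proof of Theorem \ref{thm:global}]
Rescale so that the diameter is $\Delta=\max\{1,D\}/r_0$. Then $\Ric\ge-(n-1)r_0^2$. By Theorem \ref{thm:local}, every $1$-relator has filling length at most $C(n)$. So every $1$-move can be realized by a homotopy that increases length by a bounded amount. By Proposition \ref{prop:key} with $R=R'=3\Delta$, every loop of length at most $3\Delta$ has filling length at most $C(n,D)$. Hence there is $E=E(n,D)\ge\Delta$ such that every path of length at most $2\Delta$ is homotopic to a minimal geodesic, with fixed endpoints, through paths of length at most $E$.

Let $P$ be a finite $m$-complex, and let $F:P\times[0,1]\to M$ be a family of paths from $p$ to $q$. Choose $\epsilon>0$ smaller than a tenth of the injectivity radius. Triangulate $P$ and divide $[0,1]$ so that $F$ maps each product of a simplex and a subinterval to a set of diameter less than $\epsilon$. After reparametrizing $[0,1]$, we may assume that $F(y,t)$ is independent of $t$ near each division point.

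We construct a continuous family of paths $\sigma(y,t)$ from $p$ to $F(y,t)$, with $\sigma(y,0)$ constant, such that
$$|\sigma(y,t)|\le(3j+1)E\quad\text{for $y$ in the $j$-skeleton of $P$.}$$
We allow the parameter interval of a path to vary, so that concatenation is associative and trivial paths are identities.

Let $v$ be a vertex. On each subinterval, let $\sigma(v,t)$ be a minimal geodesic from $p$ to the last division point of $F(v,\cdot)$, followed by the short geodesic to $F(v,t)$. While $F(v,\cdot)$ rests at the next division point, deform this path to a minimal geodesic through paths of length at most $E$.

Let $\Sigma$ be a $j$-simplex with a vertex $v$, where $j\ge1$. The family $\sigma$ is already defined on $Z=\Sigma\times\{0\}\cup\partial\Sigma\times[0,1]$. For $w=(y,t)\in\Sigma\times[0,1]$, let $\tau_w:[0,1]\to M$ be $\sigma(v,t)$ followed by the short geodesic from $F(v,t)$ to $F(w)$. Let $\theta:\Sigma\times[0,1]\to Z$ be a retraction. Near $Z$, the paths $\tau_w$ and $\tau_{\theta(w)}$ are uniformly $\epsilon$-close. Choose a continuous function $u$ with values in $[0,1]$ that equals $1$ on $Z$ and vanishes outside such a neighborhood. Define $\sigma(w)$ as follows:
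\begin{itemize}
\item follow $\sigma(\theta(w))$;
\item go back along $\tau_{\theta(w)}$ to time $u(w)$;
\item cross to $\tau_w(u(w))$ by the short geodesic;
\item follow $\tau_w$ to its end.
\end{itemize}
When $u(w)=0$, the crossing is the trivial path at $p$. This extends $\sigma$ continuously and adds at most $2E+3\epsilon\le3E$ to the length bound.

The paths $\sigma(y,t)\,F(y,\cdot)|_{[t,1]}$ form a homotopy from $F$ to the family $\sigma(\cdot,1)$. This proves (2). Now let $P$ be a point and $F=\gamma$. The homotopy then consists of loops of length at most $|\gamma|+E$, and it ends at the constant loop. This proves (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geodesic}]
If $M$ is not simply connected, a shortest non-contractible loop is a closed geodesic of length at most $2\diam M$. Assume that $M$ is simply connected.

By the Hurewicz theorem, $\pi_m(\Omega_{p,p}M)=\pi_{m+1}(M)\neq0$ for some $1\le m\le n-1$. By Theorem \ref{thm:global}, a non-zero class is represented by a family of loops of length at most $L=Cn\diam M$. We may replace these loops by inscribed broken geodesics of constant speed. Suppose that there is no closed geodesic of length at most $L$. Then curve shortening deforms the family, in the free loop space, into the constant loops \cite{Klingenberg}. This is impossible, because $\pi_m$ of the free loop space is $\pi_m(\Omega_{p,p}M)\oplus\pi_m(M)$, and the constant loops give the second summand.

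For the last statement we follow Schwarz \cite{Schwarz}; see also \cite{NR13}. The minimal model of $M$ has an odd generator of degree at most $2n-1$. Otherwise its first generator would be even and closed, and a power of it would be non-zero in cohomology in some degree between $n+1$ and $2n$. Hence the free graded commutative algebra $H^*(\Omega_{p,q}M;\mathbb Q)$ contains a class $a$ of even degree $j\in[2,2n-2]$, all of whose powers are non-zero. The class $a^k$ is detected by a map from a finite $kj$-complex. By Theorem \ref{thm:global}, it is detected by a family of broken geodesics of constant speed and length at most $L_k=C(kj+1)\diam M$. So the sublevel set $\{\int_0^1|\dot c|^2\le L_k^2\}$ of the energy has cup length at least $k$. By Lusternik-Schnirelmann theory, it contains at least $k$ critical points. These are the required geodesics.
\end{proof}

\end{document}
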